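# Short geodesics, switchings, and random triangulations of high genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose a triangulation with $2n$ faces and genus $g$ uniformly at random, where $g/n\to\theta\in(0,1/2)$. We prove that its numbers of primitive closed geodesics of lengths $k=1,2,\dots$ converge to independent Poisson random variables with means $(\cosh k\rho-1)/k$, for an explicit $\rho=\rho(\theta)$. It follows that the systole is tight, and we find its limiting law.

These means are an exact discretization of the intensity found by Mirzakhani and Petri (2019) for random hyperbolic surfaces. The proof counts switchings that cut a triangulation along a canonical shortest cycle in each homotopy class.

## 1. Introduction

Let $T$ be a triangulation of a closed oriented surface. The *length* of a free homotopy class is the least number of edges of a closed walk in that class. A nontrivial class is *primitive* if it is not a proper power. Let $C_k$ be the number of unoriented primitive classes of length $k$. The sequence $(C_k)$ is the *length spectrum* of $T$. The least $k$ with $C_k>0$ is the *systole*, or edge-width, of $T$.

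Now let $T$ be uniform among rooted triangulations with $2n$ faces and genus $g$, where $g/n\to\theta\in(0,1/2)$. Budzinski and Louf [BL] proved that $T$ converges locally to one of the planar stochastic hyperbolic triangulations. Budzinski, Chapuy, and Louf [BCL] showed that its diameter is logarithmic. The local limit is planar, so it does not detect the length spectrum.

Short cycles have Poisson statistics in several related models, beginning with random regular graphs [Bol]. Mirzakhani and Petri [MP] showed that the length spectrum of a Weil–Petersson random surface of large genus converges to a Poisson process of intensity $(\cosh x-1)\,dx/x$. Janson and Louf proved Poisson limits for maps with one face [JL1, JL2], and Barazer, Giacchetto, and Liu did so for metric maps with a fixed number of faces [BGL].

Much less is known when the genus, the number of faces, and the number of vertices all grow linearly. The closest result we know is due to Louf [Lou]. He showed that a random bipartite quadrangulation in this regime has a short non-separating cycle with probability bounded away from zero. This leaves open whether the systole is tight and what the law of the length spectrum is.

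We answer both questions for triangulations. Define $\rho>0$ by
$$
1-2\theta=\frac{3\rho\coth(\rho/2)}{5+\cosh\rho}. \tag{1}
$$
Theorem 10 shows that the $C_k$ converge jointly to independent Poisson random variables with means
$$
\mu_k=\frac{\cosh k\rho-1}{k}.
$$
The theorem concerns fixed lengths and gives no rate of convergence.

Section 2 collects the enumerative results we cite and derives two estimates from them. Section 3 proves the Poisson limit. In Section 4 we deduce the law of the systole and recover the Mirzakhani–Petri process as $\theta\to0$.

### 1.1. Switchings and tight boundaries

In a switching argument such as [MWW], one removes a short cycle by a local operation and compares the numbers of ways to do and undo it. Here the forward operation cuts the surface along a cycle, which leaves two holes and lowers the genus by one. The backward operation glues two holes together. There are of order $n^2$ places for the holes, while lowering the genus divides the number of triangulations by a factor of order $n^2$. This is also the strategy of [MP].

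The discrete setting has an extra difficulty. A class can contain many short cycles, so cycles occur in clumps. We therefore cut only along the leftmost shortest cycle of each class. This produces holes whose boundaries cannot be shortened, which are called *tight*. Splitting an arbitrary boundary into a tight one and a planar annulus is an idea we take from Bouttier, Guitter, and Miermont [BGM]. We prove the version we need. We never have to enumerate the annuli, because the product of the weights of the two holes is determined by a matrix factorization.

## 2. Preliminaries

A *map* is a connected graph cellularly embedded in a closed oriented surface, up to orientation-preserving homeomorphism. Loops and multiple edges are allowed. A *cycle* is a closed walk with no repeated vertex or edge. Let $\tau(n,g)$ count triangulations of genus $g$ with $2n$ faces, rooted at an oriented edge. Set $\tau(0,0)=1$.

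Let $\mathcal M_g(F;\boldsymbol\ell)$, for $\boldsymbol\ell=(\ell_1,\dots,\ell_b)$, be the set of genus $g$ maps with $b$ labelled faces of degrees $\ell_i$ and $F$ other faces, all triangles. The labelled faces are *holes*, and each is rooted at one of its sides. Write $M_g(F;\boldsymbol\ell)$ for the size of this set and $|\boldsymbol\ell|=\sum\ell_i$. The set is empty unless $F+|\boldsymbol\ell|$ is even. Placing a new vertex in each hole and joining it to all corners shows that
$$
M_g(F;\boldsymbol\ell)\le(6m)^{b-1}\tau(m,g),\qquad 2m=F+|\boldsymbol\ell|. \tag{2}
$$
A *core* is a map whose holes are bounded by pairwise vertex-disjoint cycles. For any map $M$, let $M^\circ$ be its surface with one point removed from each hole.

With $\rho$ as in (1), put
$$
h=\frac1{4\cosh^2(\rho/2)},\qquad \lambda=\lambda(\theta)=\frac h{(1+8h)^{3/2}},\qquad t=\sqrt\lambda .
$$
This is the parameter $\lambda(\theta)$ of [BL], whose defining equation in terms of $h$ becomes (1) under this substitution. It is continuous and strictly decreasing in $\theta$, with $\lambda(0)=\lambda_c=1/(12\sqrt3)$.

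**Proposition 1** ([BL]). *Let $n\to\infty$ with $0\le g\le(n+1)/2$ and $g/n\to\theta$.*

*(a) If $\theta\in[0,1/2)$, then $\tau(n-1,g)/\tau(n,g)\to\lambda(\theta)$.*

*(b) If $\theta\in[0,1/2]$, then $\tau(n,g)=n^{2g}e^{f(\theta)n+o(n)}$. Here $f$ is continuous, $f(0)=\log(1/\lambda_c)$, and for $\theta>0$,*
$$
f(\theta)=2\theta\log\frac{12\theta}e+\theta\,\Phi(1/\theta),\qquad \Phi(v)=\int_2^v\log\frac1{\lambda(1/u)}\,du .
$$

**Proposition 2** ([GJ], [Kri]). *For $n\ge2$,*
$$
\begin{aligned}
(n+1)\tau(n,g)={}&4n(3n-2)(3n-4)\,\tau(n-2,g-1)+4(3n-1)\,\tau(n-1,g)\\
&+4\sum_{i+j=n-2}\ \sum_{g_1+g_2=g}(3i+2)(3j+2)\,\tau(i,g_1)\tau(j,g_2).
\end{aligned} \tag{3}
$$
*In genus zero, $\tau(i,0)=2\cdot4^i(3i)!!\big/\big((i+1)!\,(i+2)!!\big)$.*

The next proposition lists Tutte's equation and the classical disc and cylinder formulas. A hole of degree zero is allowed only in the one-vertex map, so $M_0(0;0)=1$. Define
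$$
w_\ell(z)=\sum_FM_0(F;\ell)z^F,\qquad A_{\ell\ell'}(z)=\sum_FM_0(F;\ell,\ell')z^F .
$$
By (2), these converge for $|z|<\sqrt{\lambda_c}$. Let $R,S$ be the power series in $z$ solving
$$
R=1+2zRS,\qquad S=z(S^2+2R).
$$

**Proposition 3** ([Eyn, Chapters 1 and 3]).

*(a) For $\ell\ge1$ and a list $L$ of further holes,*
$$
\begin{aligned}
M_g(F;\ell,L)={}&M_g(F-1;\ell+1,L)+\sum_{\ell'\in L}\ell'M_g(F;\ell+\ell'-2,L\setminus\ell')\\
&+\sum_{i+j=\ell-2}\Big[M_{g-1}(F;i,j,L)+\sum M_{g_1}(F_1;i,L_1)M_{g_2}(F_2;j,L_2)\Big].
\end{aligned}
$$
*The inner sum is over $g_1+g_2=g$, $F_1+F_2=F$, and $L_1\sqcup L_2=L$.*

*(b) With $W(x)=\sum_{\ell\ge0}w_\ell x^{-\ell-1}$,*
$$
x-zx^2-2W(x)=(1-zS-zx)\sqrt{(x-S)^2-4R}.
$$

*(c) With $P_{\ell k}=[\zeta^k]\big(S+\sqrt R(\zeta+\zeta^{-1})\big)^\ell$, we have $A_{\ell\ell'}=\sum_{k\ge1}kP_{\ell k}P_{\ell'k}$.*

Eliminating $S$ gives $R^2=1+8z^2R^3$. In particular $R$ has no zero in $|z|<\sqrt{\lambda_c}$. At $z=t$,
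$$
\lambda R^3=h,\qquad R^2=1+8h. \tag{4}
$$

From now on $n\to\infty$ and $g/n\to\theta\in(0,1/2)$. Every statement holds for all such sequences, so it also holds after bounded shifts of $n$ and $g$. Implicit constants may depend on $\theta$ and on the parameters declared fixed.

Our first estimate says that when a surface is split, one piece takes nearly all the faces and all the genus. Estimates of this kind also underlie [BCL].

**Lemma 4.** *Fix $s\ge1$, $q\ge0$, and $\eta>0$. There is $c>0$ such that, uniformly over $m_1+\dots+m_s=n$ and $g_1+\dots+g_s=g$ with $m_1\ge\eta n$,*
$$
\prod_{i=1}^s\tau(m_i,g_i)=O\big(e^{-c(n-m_1)}\,n^{-2\min(q,\,g-g_1)}\,\tau(n,g)\big).
$$

*Proof.* Put $m=n-m_1$ and $a=g-g_1$. We may assume the product is nonzero, so that $2a\le m+s$. Fix $\delta>0$ with $\lambda e^{2\delta}<\lambda_c$. Since $f$ is continuous, Proposition 1(b) gives $K\ge1$ such that
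$$
\tau(m',g')=O\big((e^\delta/\lambda_c)^{m'}(Km')^{2g'}\big)\quad\text{for all }m',g'. \tag{5}
$$
By Proposition 1(a), we can choose $0<\epsilon<\lambda/(2K)$ so that, for large $n$, the ratio $\tau(n'-1,g)/\tau(n',g)$ is within a factor $e^\delta$ of $\lambda$ whenever $|n'-n|\le\epsilon n$.

Suppose first that $m\le\epsilon n$. By (3), $\tau(m',g'-1)\le(m')^{-2}\tau(m'+2,g')$. Applying this $a$ times,
$$
\tau(m_1,g_1)\le(2/n)^{2a}\tau(n-m+2a,g)=O\big((2/n)^{2a}(\lambda e^\delta)^{m-2a}\tau(n,g)\big).
$$
Use (5) for the other factors. The product is
$$
O\Big(\big(\lambda e^{2\delta}/\lambda_c\big)^m\,\big(2Km/(\lambda n)\big)^{2a}\,\tau(n,g)\Big).
$$
Since $2Km/(\lambda n)\le1$, this gives the claim.

For $m>\epsilon n$, it suffices to show that the product is exponentially smaller than $\tau(n,g)$. By compactness we may assume that $(m_i/n,g_i/n)\to(x_i,y_i)$. At least two of the $x_i$ are positive. Define
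$$
\Lambda(x,y)=2y\log(12y/e)+y\Phi(x/y)\quad(y>0),\qquad \Lambda(x,0)=x\log(1/\lambda_c).
$$
By Proposition 1(b) and (5), we need only show that $\sum_i\Lambda(x_i,y_i)<\Lambda(1,\theta)$.

The function $\Phi$ is concave, so its tangent at $1/\theta$ gives
$$
y\Phi(x/y)\le y\Phi(1/\theta)+(x-y/\theta)\log(1/\lambda).
$$
When $y=0<x$, the left side is read as $x\log(1/\lambda_c)$ and the inequality is strict. The right sides sum to $\theta\Phi(1/\theta)$. Also $\sum y_i\log y_i\le\theta\log\theta$, strictly if two of the $y_i$ are positive. At least one of these two strict inequalities applies. ∎

We believe that the existence of the next limit has also been shown in recent work of Louf. We include a proof because we need its value.

**Lemma 5.** *We have*
$$
\frac{36n^2\,\tau(n,g-1)}{\tau(n,g)}\longrightarrow\Psi:=\frac{1-4h}{\lambda^2(1+8h)}.
$$

*Proof.* Divide (3) by $n\tau(n,g)$. By Lemma 4, we may pass to the limit term by term in the double sum, and only terms whose smaller piece is planar survive. Hence
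$$
\frac{36n^2\tau(n-2,g-1)}{\tau(n,g)}\longrightarrow1-12\lambda\Big(1+2\sum_{i\ge0}(3i+2)\tau(i,0)\lambda^{i+1}\Big).
$$
Lagrange inversion applied to $h=\lambda(1+8h)^{3/2}$ gives
$$
[\lambda^{i+1}]\sqrt{1+8h}=\frac{4\cdot8^i}{i+1}\binom{(3i+2)/2}{i}=2(3i+2)\tau(i,0).
$$
The limit is therefore $1-12\lambda\sqrt{1+8h}=(1-4h)/(1+8h)$. Now apply Proposition 1(a) twice. ∎

## 3. Poisson approximation of geodesic counts

Fix $r\ge1$ throughout this section.

### 3.1. Shortest cycles in a homotopy class

Call a map $M$ *good* if, for each connected subgraph $H$ with at most $2r$ edges, the image of $\pi_1(H)$ in $\pi_1(M^\circ)$ is cyclic or trivial. Otherwise call it *bad*. Call a subgraph *thin* if it lies in a disjoint union of annuli and once-punctured discs whose complement in $M^\circ$ is connected.

**Lemma 6.** *Fix $E$ and $\boldsymbol\ell=(\ell_1,\dots,\ell_b)$, and let $F=2n+O(1)$. Consider pairs $(M,H)$ in which $H$ is a subgraph of $M$ such that*

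- *$H$ has at most $E$ edges and contains the boundary of every hole;*
- *every component of $H$ carries a closed walk that is noncontractible in $M^\circ$;*
- *$H$ is not thin.*

*There are $O(n^{b-2}\tau(n,g))$ such pairs with $M\in\mathcal M_g(F;\boldsymbol\ell)$. There are $O(\tau(n,g)/n)$ such pairs with $M$ a rooted triangulation of genus $g$ with $2n$ faces.*

*Proof.* Take $b=0$ in the second case. Cutting along $H$ separates $M$ into its holes and a bounded number of triangulated surfaces $Y_1,\dots,Y_s$ with boundary, which we regard as cores. Let $Y_i$ have genus $g_i$ and $b_i$ boundary components. Let $2m_i$ be its number of triangles plus its perimeter. Order the pieces so that $m_1$ is largest.

Shrink $Y_1$ slightly away from $H$, and let $Z$ be its complement in $M^\circ$. Then
$$
\chi(Z)=b_1-b-2(g-g_1).
$$
Every component of $Z$ contains a component of $H$, so none is a disc. If $\chi(Z)=0$, every component is an annulus or a once-punctured disc, and $H$ is thin. Hence $\chi(Z)\le-1$.

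The pair $(M,H)$ is determined by the rooted pieces and the pattern in which their boundary edges are glued. There are boundedly many patterns. Each fixes the $b_i$, the sum $n'=\sum m_i=n+O(1)$, and the sum $g'=\sum g_i=g-O(1)$.

Fix a pattern. Let $q$ be the least nonnegative integer with
$$
b_1-b-2(g-g')-2q\le-1 .
$$
Then $g'-g_1\ge q$. Given $n'-m_1$, the number of choices of the remaining $m_i,g_i$ is polynomial in $n'-m_1$. By (2) and Lemmas 4 and 5, the number of choices of the pieces is
$$
O\big(n^{b_1-1-2q}\,\tau(n',g')\big)=O\big(n^{b_1-1-2q-2(g-g')}\,\tau(n,g)\big)=O\big(n^{b-2}\tau(n,g)\big).
$$
When $b=0$, the root contributes a further factor of at most $6n$. ∎

If $M$ is bad, we can take $H$ to be a subgraph witnessing this, together with the hole boundaries. So the same bounds hold for the number of bad maps.

A hole of a map $M$ that is bounded by a cycle is *tight* if no closed walk freely homotopic to that cycle in $M^\circ$ is shorter. It is *strictly tight* if every other such closed walk is longer. Closed walks are taken up to cyclic shift.

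**Lemma 7.** *Let $M$ be good, and suppose that $M^\circ$ is a cylinder or has negative Euler characteristic.*

*(a) Every shortest walk in a primitive class of length at most $r$ is a cycle. Such cycles from different unoriented classes are vertex-disjoint. Each oriented class of this kind has a unique leftmost shortest cycle, as defined in the proof.*

*(b) Cut $M$ along disjoint cycles $\alpha_1,\dots,\alpha_j$ of length at most $r$ that are noncontractible and pairwise non-homotopic in $M^\circ$. Orient $\alpha_i$. It is the leftmost shortest cycle of its class if and only if the new hole bounding the surface on its left is strictly tight and the one bounding the surface on its right is tight.*

*Proof.* We use standard facts on curves and covers; see [FM, Chapter 1]. A noncontractible cycle is primitive. For a primitive class $\gamma$, the cover $\widetilde M$ of $M^\circ$ corresponding to $\langle\gamma\rangle$ is a cylinder. Each closed walk in $\gamma$ has exactly one closed lift. All other lifts of noncontractible cycles, apart from the closed lifts of those in $\gamma^{\pm1}$, are properly embedded lines.

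Call a noncontractible cycle of $\widetilde M$ a *ring*, and orient it along $\gamma$. Write $\alpha\le\alpha'$ if the region to the left of $\alpha$ is contained in the region to the left of $\alpha'$. Every closed walk with nonzero winding number contains a ring. The shortest walks in $\gamma$ therefore correspond to the shortest rings, and there are finitely many of these.

For any two rings there are rings $\alpha_-\le\alpha,\alpha'\le\alpha_+$ with
$$
|\alpha_-|+|\alpha_+|\le|\alpha|+|\alpha'|. \tag{6}
$$
To see this, let $X,X'$ be the two left regions. For a region $X''$, let $\partial X''$ be the set of edges having $X''$ on exactly one side. Checking each edge gives
$$
|\partial(X\cap X')|+|\partial(X\cup X')|\le|\alpha|+|\alpha'|.
$$
Both edge sets on the left have even degrees. A generic path joining the ends of the cylinder crosses each an odd number of times. Hence each contains a ring, and these rings serve as $\alpha_-$ and $\alpha_+$.

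By (6), any two shortest rings have a common lower bound that is also shortest. There is therefore a least shortest ring. Its projection is what we call the *leftmost* shortest cycle.

Next we use goodness. Let $H$ be a connected subgraph with at most $2r$ edges that contains the projection of a ring $\alpha$. The image of $\pi_1(H)$ is cyclic and contains the primitive element $\gamma$, so it equals $\langle\gamma\rangle$. By the lifting criterion:

$(*)$ The component of the preimage of $H$ that contains $\alpha$ projects homeomorphically onto $H$.

Thus rings of length at most $r$ project to cycles. Such a cycle cannot meet a noncontractible cycle of length at most $r$ from another unoriented class, since that cycle would then have a closed lift. This proves (a).

For (b), let $\gamma$ be the class of $\alpha_i$, and let $\alpha$ be its closed lift. Every other lift of $\alpha_1,\dots,\alpha_j$ is a line disjoint from $\alpha$, and so cuts off a half-plane. Cut $\widetilde M$ along all the lifts, and let $\widetilde Y$ be the piece immediately to the left of $\alpha$. It is a half-cylinder with half-planes removed. It covers the piece of $M$ to the left of $\alpha_i$. Its closed walks of winding number one correspond to the closed walks in that piece that are homotopic to the new boundary.

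By $(*)$, a ring of length at most $r$ meets none of the lines. It cannot lie in a half-plane. So if it is $\le\alpha$, it lies in $\widetilde Y$. It follows that the left hole is strictly tight exactly when every other ring $\le\alpha$ is longer than $\alpha$. In the same way, the right hole is tight exactly when no ring $\ge\alpha$ is shorter than $\alpha$.

Both conditions hold if $\alpha$ is the least shortest ring. Conversely, assume them, and let $\alpha'$ be a ring with $|\alpha'|\le|\alpha|$. Both terms on the left of (6) are at least $|\alpha|$. Hence $|\alpha'|=|\alpha_-|=|\alpha|$, which forces $\alpha=\alpha_-\le\alpha'$. ∎

### 3.2. Counting maps with holes

Unless a variable is displayed, the series $R,S,w_\ell,P_{\ell k},A_{\ell\ell'}$ are evaluated at $z=t$. Define
$$
\beta_k=\frac t{\sqrt R}\,\frac{\sinh(k\rho/2)}{\sinh(\rho/2)},\qquad a_\ell=\sum_{k=1}^\ell P_{\ell k}\beta_k .
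$$

**Lemma 8.** *Fix $b\ge1$ and $\boldsymbol\ell=(\ell_1,\dots,\ell_b)$. If $F=2n+O(1)$ and $F+|\boldsymbol\ell|$ is even, then*
$$
\frac{M_g(F;\boldsymbol\ell)}{(6n)^{b-1}\,t^{2n-F}\,\tau(n,g)}\longrightarrow\prod_{i=1}^ba_{\ell_i}.
$$

*Proof.* Define $u_0=0$, $u_1=t$, and the remaining $u_\ell$ by
$$
u_\ell=tu_{\ell+1}+2\sum_{i+j=\ell-2}w_iu_j\qquad(\ell\ge1). \tag{7}
$$
Thus $u_2=1$ and $u_3=1/t$. We first prove the lemma with $u$ in place of $a$, by induction on $b$.

The case $\ell_1=3$ follows from Proposition 1(a), the induction hypothesis, and the identities
$$
M_g(2m-1;3)=\tau(m,g),\qquad M_g(F;3,L)=3(F+1)M_g(F+1;L)\quad(L\ne\emptyset).
$$

Now consider Tutte's equation with $b$ holes. By (2) and Lemma 5, the terms that merge two holes and the terms of genus $g-1$ are $O(n^{b-2}\tau(n,g))$. By (2) and Lemma 4, the same bound holds for the sum of the product terms whose smaller piece has positive genus or contains a hole from $L$. Hence
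$$
\begin{aligned}
M_g(F;\ell,L)={}&M_g(F-1;\ell+1,L)+2\sum_{i+j=\ell-2}\sum_{F_1}M_0(F_1;i)\,M_g(F-F_1;j,L)\\
&+O\big(n^{b-2}\tau(n,g)\big).
\end{aligned}
$$
A map of genus $g$ has $m\ge2g-1$ in (2). So Lemma 4 also lets us pass to the limit term by term in $F_1$.

The double sum vanishes for $\ell\le2$. Thus the case $\ell_1=3$ gives the cases $\ell_1=2$ and $\ell_1=1$. For $\ell\ge3$, the equation and (7) give the case $\ell_1=\ell+1$ from the cases $\ell_1\le\ell$. This completes the induction.

It remains to show that $u_\ell=a_\ell$. Put $Q(x)=\sum u_\ell x^{-\ell-1}$. The recursion says that $(x-tx^2-2W(x))Q(x)=-t^2$. By Proposition 3(b),
$$
Q(x)=\frac t{(x-x_0)\sqrt{(x-S)^2-4R}},\qquad x_0=\frac1t-S .
$$
By (4), $(x_0-S)/\sqrt R=1/(tR^{3/2})=2\cosh(\rho/2)$. Substituting $x=S+\sqrt R(\zeta+\zeta^{-1})$ gives, for large $|\zeta|$,
$$
Q(x)\,dx=\frac t{\sqrt R}\,\frac{d\zeta}{(\zeta-e^{\rho/2})(\zeta-e^{-\rho/2})}=\sum_{k\ge1}\beta_k\zeta^{-k-1}\,d\zeta .
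$$
Multiply by $x^\ell$ and integrate around a large circle to get $u_\ell=a_\ell$. ∎

For $b=2j$, let $N_g(F;\mathbf k)$ count the cores in $\mathcal M_g(F;\mathbf k)$ whose odd-numbered holes are strictly tight and whose even-numbered holes are tight.

**Lemma 9.** *For fixed $k_1,\dots,k_j\le r$,*
$$
\frac{N_g(2n;k_1,k_1,\dots,k_j,k_j)}{(6n)^{2j-1}\,\tau(n,g)}\longrightarrow\prod_{i=1}^j\beta_{k_i}^2 .
$$

*Proof.* A *funnel* of type $(\ell,k)$ is a planar map with two holes of degrees $\ell$ and $k$, the second bounded by a cycle, and all other faces triangles. Let $U_{\ell k}(z)$ count by triangles the funnels whose second hole is tight. Let $V_{\ell k}(z)$ count those whose second hole is strictly tight. Regard $U,V,A,P$ as $r\times r$ matrices, and put $D=\operatorname{diag}(1,1/2,\dots,1/r)$. The matrices $U,V,P$ are lower triangular.

*Step 1: cylinders.* Every planar map with two holes is good. Cut it along the shortest noncontractible cycle nearest the second hole. By Lemma 7, this gives a funnel counted by $U$ and one counted by $V$, and every pair of such funnels with the same $k$ arises in this way. The cycle can be rooted in $k$ ways, so
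$$
A(z)=U(z)\,D\,V(z)^{\mathsf T}. \tag{8}
$$
Proposition 3(c) gives $\det A(z)=\prod_{k\le r}kR(z)^k$, which has no zero in $|z|<\sqrt{\lambda_c}$. The entries of $U$ and $V$ converge in this disc. Hence $U^{-1}$ and $V^{-1}$ are analytic there.

*Step 2: high genus.* Let $M\in\mathcal M_g(F;\boldsymbol\ell)$ be good, with all $\ell_i\le r$. Among the shortest cycles homotopic to the $i$th hole, choose the farthest from the hole if $i$ is odd, and the nearest if $i$ is even. These are the leftmost ones for the two orientations.

The chosen cycles are disjoint, and each bounds a disc containing its own hole and no other. Cutting along them gives $b$ funnels and a core. By Lemma 7, the core is counted by $N_g$ and the funnels are counted alternately by $U$ and $V$. The same lemma shows that $M$ has no other such decomposition, apart from the $\prod k_i$ choices of roots.

Let
$$
B(z)=\sum_{e\ge0}B^{(e)}z^e=\big(U(z)D\otimes V(z)D\big)^{\otimes j}.
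$$
We claim that for $F=2n+O(1)$,
$$
M_g(F;\boldsymbol\ell)=\sum_{\mathbf k}\sum_{e\ge0}B^{(e)}_{\boldsymbol\ell\mathbf k}\,N_g(F-e;\mathbf k)+o\big(n^{b-1}\tau(n,g)\big). \tag{9}
$$
Each good map contributes exactly one to the sum. By (2) and Lemma 4, the terms with $e>e_0$ total $O(\exp(-ce_0)\,n^{b-1}\tau(n,g))$ for some $c>0$. For $e\le e_0$ there are finitely many choices of funnels, and the funnels together with the glued map determine the core. By Lemma 6, bad maps contribute $O_{e_0}(n^{b-2}\tau(n,g))$ to these terms and to the left side. Letting $n\to\infty$ and then $e_0\to\infty$ proves (9).

*Step 3: inversion.* Pass to any subsequence along which all the limits
$$
\xi_{\mathbf k}(d)=\lim\frac{N_g(2n-d;\mathbf k)}{(6n)^{b-1}\,t^d\,\tau(n,g)},\qquad d\in\mathbb Z,
$$
exist. Since $N_g\le M_g$, Lemma 8 bounds them uniformly in $d$. By (9), the tail bound above, and Lemma 8,
$$
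\sum_{\mathbf k,e}B^{(e)}_{\boldsymbol\ell\mathbf k}\,t^e\,\xi_{\mathbf k}(d+e)=\mathbf 1\{d+|\boldsymbol\ell|\text{ even}\}\prod_ia_{\ell_i}.
$$
The power series of $B^{-1}$ converges absolutely at $t$, so this convolution can be inverted on bounded sequences. The coefficient $B^{(e)}_{\boldsymbol\ell\mathbf k}$ vanishes unless $e+|\boldsymbol\ell|+|\mathbf k|$ is even, and the coefficients of $B^{-1}$ inherit this property. Therefore, when $|\mathbf k|$ is even,
$$
\xi_{\mathbf k}(0)=\prod_{i\text{ odd}}\sigma_{k_i}\prod_{i\text{ even}}\sigma'_{k_i},\qquad \sigma=(U(t)D)^{-1}a,\quad \sigma'=(V(t)D)^{-1}a,
$$
where $a=(a_1,\dots,a_r)^{\mathsf T}$. This does not depend on the subsequence.

Finally, use (8) and then the identities $A=PD^{-1}P^{\mathsf T}$ and $a=P\beta$:
$$
\sum_{k\le r}\frac{\sigma_k\sigma'_k}k=a^{\mathsf T}A^{-1}a=\sum_{k\le r}\frac{\beta_k^2}k .
$$
This holds for every $r$. By triangularity, $\sigma_k$ and $\sigma'_k$ do not depend on $r$. Hence $\sigma_k\sigma'_k=\beta_k^2$. ∎

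### 3.3. Counting switchings

**Theorem 10.** *Let $T$ be a uniform rooted triangulation with $2n$ faces and genus $g$, where $g/n\to\theta\in(0,1/2)$. Define $\rho$ by (1). For every fixed $r$,*
$$
(C_1,\dots,C_r)\xrightarrow{\ d\ }(Z_1,\dots,Z_r),
$$
*where the $Z_k$ are independent Poisson random variables with*
$$
\mathbf EZ_k=\mu_k=\frac{\cosh k\rho-1}k .
$$
*With probability tending to one, the classes counted by $C_1,\dots,C_r$ have shortest representatives that are disjoint cycles and whose union does not separate $T$.*

*Proof.* Fix $k_1,\dots,k_j\le r$. Let $X$ count ordered $j$-tuples of distinct unoriented primitive classes with these lengths. The joint factorial moments of $(C_1,\dots,C_r)$ are the expectations of such variables.

Consider configurations consisting of a rooted triangulation and an ordered tuple of oriented, rooted cycles of lengths $k_1,\dots,k_j$. Require the cycles to be disjoint, noncontractible, and pairwise non-homotopic as unoriented curves. Call a configuration *exceptional* if the triangulation is bad or the union of the cycles separates it.

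There are $O(\tau(n,g)/n)$ exceptional configurations. If the triangulation is bad, apply Lemma 6 to the union of the cycles and a subgraph witnessing badness. If the cycles separate, their union is not thin: otherwise each annulus would contain at most one of them, and their complement would be connected. So Lemma 6 applies again. In both cases each subgraph arises from boundedly many tuples.

We now match the remaining configurations with cores.

*Forward switching.* Take a good triangulation and a tuple counted by $X$. Orient each class, take its leftmost shortest cycle, and root that cycle. There are $\prod2k_i$ ways to do this. Cut along the cycles. Unless the configuration is exceptional, Lemma 7 shows that the result is a core counted by $N_{g-j}(2n;k_1,k_1,\dots,k_j,k_j)$. The root of the triangulation marks one of the $6n$ sides of its triangles.

*Backward switching.* Take such a core with a marked side. For each $i$, glue hole $2i-1$ to hole $2i$, matching their roots. This gives a rooted triangulation of genus $g$ with $j$ disjoint cycles. Their union does not separate, so they are noncontractible and pairwise non-homotopic. If the triangulation is good, Lemma 7 shows that they are the leftmost shortest cycles of their classes.

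The two operations are inverse to each other away from exceptional configurations. Hence
$$
\Big(\prod_{i=1}^j2k_i\Big)\,\mathbf E\big[X\mathbf 1_{\{T\text{ good}\}}\big]=\frac{6n\,N_{g-j}(2n;k_1,k_1,\dots,k_j,k_j)}{\tau(n,g)}+O(1/n).
$$
By Lemma 9 in genus $g-j$ and Lemma 5 applied $j$ times, the right side tends to $\prod_i\Psi\beta_{k_i}^2$. By (4),
$$
\frac{\Psi\lambda}R=\frac{1-4h}{\lambda R^3}=\frac1h-4=4\sinh^2(\rho/2).
$$
Therefore
$$
\frac{\Psi\beta_k^2}{2k}=\frac{2\sinh^2(k\rho/2)}k=\mu_k .
$$

All joint factorial moments of $\mathbf 1_{\{T\text{ good}\}}(C_1,\dots,C_r)$ thus converge to those of $(Z_1,\dots,Z_r)$. This implies convergence in law [JLR, Section 6.1]. By Lemma 6, $T$ is good with probability $1-O(1/n)$, so the indicator can be dropped.

For the last assertion, $C_1+\dots+C_r$ is tight, and for each fixed $j$ an exceptional configuration with $j$ cycles occurs with probability $O(1/n)$. Now apply Lemma 7(a). ∎

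## 4. The systole of a random triangulation

A shortest noncontractible closed walk is a cycle, so its class is primitive. The systole $\operatorname{sys}(T)$ is therefore the length of the shortest noncontractible cycle of $T$.

**Corollary 11.** *In the setting of Theorem 10, for every $r\ge1$,*
$$
\mathbf P[\operatorname{sys}(T)>r]\longrightarrow\exp\Big(-\sum_{k=1}^r\frac{\cosh k\rho-1}k\Big).
$$
*In particular, the systole is tight. With probability tending to one, it is attained by a non-separating cycle.*

*Proof.* The event is $\{C_1=\dots=C_r=0\}$, and $\sum_k\mu_k=\infty$. Apply both parts of Theorem 10. ∎

For small $\theta$, the limit reproduces the hyperbolic one after a single change of scale.

**Corollary 12.** *As $\theta\to0$, we have $\rho\sim(240\,\theta)^{1/4}$. The point process $\sum_kZ_k\delta_{k\rho}$ converges in law to the Poisson process on $(0,\infty)$ with intensity $(\cosh x-1)\,dx/x$.*

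*Proof.* Expanding (1) gives $2\theta=\rho^4/120+O(\rho^6)$. The process is Poisson, and the expected number of its points in $[x_1,x_2]$ is
$$
\sum_{x_1\le k\rho\le x_2}\rho\,\frac{\cosh k\rho-1}{k\rho}.
$$
This is a Riemann sum for $\int_{x_1}^{x_2}(\cosh x-1)\,dx/x$. ∎

*Remark 13.* Linear genus is necessary for short non-separating cycles. Suppose that $g=o(n)$. In the proof of Lemma 5, Fatou's lemma gives an upper bound in place of the limit. This bound is zero at $h=1/4$, so $n^2\tau(n,g-1)/\tau(n,g)\to0$. The expected number of non-separating $k$-cycles is at most $6nM_{g-1}(2n;k,k)/\tau(n,g)$, which tends to zero by (2) and Proposition 1(a).

Corollary 12 suggests that for $1\ll g\ll n$, the length spectrum multiplied by $(240g/n)^{1/4}$ converges to the Mirzakhani–Petri process. We do not prove this, since our argument takes $n\to\infty$ before $\theta\to0$.
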